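\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tv}[1]{\|#1\|_{TV}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}


\begin{document}
\title{Glauber dynamics for the ferromagnetic Potts model from a random start}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the $q$-state ferromagnetic Potts model at activity $\lambda$ on graphs of maximum degree $\Delta$, the Glauber dynamics can be exponentially slow once $q$ falls below roughly $\lambda^{\Delta-1}$. We show that the exponent drops to $\Delta/2$ when the initial colouring is uniformly random. If $q>\lambda^{\Delta/2}+\lambda^{(\Delta-1)/2}$, then the dynamics reaches equilibrium in polynomial time on every graph of maximum degree $\Delta$. As $\lambda\to\infty$ this bound is sharp, including its leading constant, and it matches the threshold at which approximating the partition function becomes \#BIS-hard. The proof rests on a general theorem: when the random-cluster model is subcritical, every nearly stationary distribution with small clusters is close to the Gibbs distribution. It follows that simulated annealing succeeds on every subcritical graph of bounded degree, even in the presence of metastable states.
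\end{abstract}

\section{Introduction}

The ferromagnetic Potts model with many colours has a first-order phase transition. Near such a transition, a local Markov chain can remain for a very long time in a phase which carries almost none of the equilibrium mass. Its worst-case mixing time then says little about a simulation that starts from a random colouring. This paper studies such a simulation on arbitrary graphs of bounded degree.

\medskip
\noindent
{\bf Potts model.}\
Let $G=(V,E)$ be a graph, let $q\geq 2$ be an integer and let $\lambda>1$. For a colouring $\sigma\in[q]^V$, write $\mu(\sigma)$ for the number of monochromatic edges. The Gibbs distribution at \emph{activity} $\lambda$ is
\[
\pi(\sigma)=\frac{\lambda^{\mu(\sigma)}}{Z},\qquad Z=Z(G,\lambda,q)=\sum_{\sigma}\lambda^{\mu(\sigma)}.
\]

\medskip
\noindent
{\bf Computing the partition function.}\
For $q=2$ there is a fully polynomial randomised approximation scheme (FPRAS) for $Z$ on all graphs~\cite{JS}. For $q\geq3$, approximating $Z$ is at least as hard as \#BIS, the problem of approximately counting independent sets in bipartite graphs~\cite{GJ}. Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang~\cite{GSVY} proved this hardness on graphs of maximum degree $\Delta\geq3$ whenever $\lambda$ exceeds the \emph{order--disorder point}
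\[
\lambda_o=\frac{q-2}{(q-1)^{1-2/\Delta}-1}.
\]
For fixed $\Delta$ we have $\lambda_o^{\Delta/2}=(1+o(1))\,q$ as $q\to\infty$.

\medskip
\noindent
{\bf Glauber dynamics.}\
Bordewich, Greenhill and Patel~\cite{BGP} showed that, for every $\eta>0$, the Glauber dynamics mixes rapidly on graphs of maximum degree $\Delta$ if $q$ is at least a constant multiple of $\lambda^{\Delta-1+\eta}$. They also proved slow mixing on random regular graphs with a nearby exponent. It is now known that mixing on those graphs is exponentially slow throughout the non-uniqueness region of the $\Delta$-regular tree~\cite{CGGRSV}, which begins where $q$ has order $\lambda^{\Delta-1}$.

Between $q\approx\lambda^{\Delta/2}$ and $q\approx\lambda^{\Delta-1}$ there is therefore a wide range in which the worst-case mixing time is exponential but no hardness is known. We show that in essentially all of this range the Glauber dynamics needs no modification. It is enough to start it at random.

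\subsection{Definitions}

Throughout, $G$ has $n\geq2$ vertices, $m$ edges and maximum degree at most $\Delta$, where $\Delta\geq 2$. We write $w=\lambda-1$, and $e(S)$ for the number of edges inside $S\subseteq V$.

Let $P_x$ be the transition matrix which resamples the colour of the vertex $x$. It chooses colour $a$ with probability proportional to $\lambda^{n_a}$, where $n_a$ is the number of neighbours of $x$ coloured $a$. The \emph{Glauber dynamics} has transition matrix $P=n^{-1}\sum_xP_x$. We denote the uniform distribution on $[q]^V$ by $\nu_0$. The \emph{residual} of a distribution $\nu$ on $[q]^V$ is
\[
R(\nu)=\max_{x\in V}\,\tv{\nu P_x-\nu}.
\]

Draw $\sigma$ from $\nu$, and form $F\subseteq E$ by keeping each monochromatic edge independently with probability $1-1/\lambda$. Let $\nu^*$ be the law of $F$. By~\cite{ES}, $\pi^*$ is the \emph{random-cluster measure}
\[
\varphi(F)\propto w^{|F|}q^{k(F)},
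\]
where $k(F)$ is the number of components of $(V,F)$. We call these components \emph{clusters}, and write $C_x$ for the vertex set of the cluster of $x$. A distribution $\rho$ on subsets of $E$ is \emph{$(K,c)$-subcritical} if
\[
\rho(|C_x|\geq\ell)\leq Ke^{-c\ell}\qquad\text{for all }x\in V\text{ and }\ell\geq1.
\]

\subsection{Results}

Our first theorem assumes nothing about the graph except the degree bound.

\begin{theorem}\label{th:fast}
Let $q,\Delta\geq2$ be integers and let $\lambda>1$ satisfy
\[
q>\lambda^{\Delta/2}+\lambda^{(\Delta-1)/2}.
\]
There is a constant $C=C(q,\Delta,\lambda)$ such that, for every graph of maximum degree at most $\Delta$ and every $\varepsilon\in(0,\frac12)$,
\[
\tv{\nu_0P^t-\pi}\leq\varepsilon\qquad\text{for all }t\geq(n/\varepsilon)^C.
\]
Consequently $Z$ has an FPRAS on these graphs.
\end{theorem}

For large $\lambda$, neither the exponent $\Delta/2$ nor the leading constant $1$ can be improved.

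\begin{theorem}\label{th:slow}
Let $\Delta\geq3$ and $\eta\in(0,1)$, and suppose that
\[
200\,\Delta\lambda/\eta\leq q\leq(1-\eta)\,\lambda^{\Delta/2}.
\]
There is a constant $c>0$ such that, with probability tending to $1$, a uniformly random $\Delta$-regular graph on $n$ vertices satisfies
\[
\tv{\nu_0P^t-\pi}\geq1-e^{-cn}\qquad\text{for all }t\leq e^{cn}.
\]
\end{theorem}

The main step towards Theorem~\ref{th:fast} is the following result. It says that on a subcritical graph, large clusters are the only possible source of metastability.

\begin{theorem}\label{th:local}
Fix $q,\Delta\geq2$, $\lambda_1>1$, $K\geq1$ and $c>0$. There is a constant $C$ with the following property. Let $1<\lambda\leq\lambda_1$ and $\varepsilon\in(0,\frac12)$, let $G$ have maximum degree at most $\Delta$, and let $\nu$ be any distribution on colourings of $G$. If $\varphi$ and $\nu^*$ are both $(K,c)$-subcritical and $R(\nu)\leq(\varepsilon/n)^C$, then $\tv{\nu-\pi}\leq\varepsilon$.
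\end{theorem}

The hypothesis on $\varphi$ concerns the graph $G$ alone, with no boundary conditions. In particular it does not require spatial mixing. If the activity is raised gradually, then no other hypothesis is needed.

\begin{theorem}\label{th:anneal}
Fix $q,\Delta\geq2$, $\lambda>1$, $K\geq1$ and $c>0$. There is a constant $C$ with the following property. Let $G$ have $m\geq1$ edges and maximum degree at most $\Delta$, and suppose that $\varphi$ is $(K,c)$-subcritical. Given $\varepsilon\in(0,\frac12)$, start from $\nu_0$, and for $i=1,\ldots,m$ perform $\lceil(n/\varepsilon)^C\rceil$ steps of Glauber dynamics at activity $\lambda^{i/m}$. Then the law of the final colouring is within total variation distance $\varepsilon$ of $\pi$.
\end{theorem}

For example, on an infinite vertex-transitive graph the cluster size has an exponential tail throughout the subcritical phase~\cite{DRT,Hut}. Deleting edges decreases the random-cluster measure stochastically. So Theorem~\ref{th:anneal} applies to all finite subgraphs of such a graph, for every $q$, throughout that phase.

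Theorem~\ref{th:local} is proved in Section~\ref{se:upper}, where we also reduce Theorem~\ref{th:fast} to a bound on a weighted count of connected subgraphs. Section~\ref{se:extremal} supplies that bound. Theorem~\ref{th:slow} is proved in Section~\ref{se:slow}, and the proofs of Theorems~\ref{th:fast} and~\ref{th:anneal} are assembled at the end of the paper.

\subsection{Comparison with related results and phase transitions}

Put $\lambda=e^\beta$, fix $\Delta\geq3$ and let $q\to\infty$. The picture on graphs of maximum degree $\Delta$ is now as follows.
\begin{itemize}
\item[(a)] From the worst start, rapid mixing ends at $\beta=\frac{1+o(1)}{\Delta-1}\log q$; see~\cite{BGP,CGGRSV}.
\item[(b)] From a random start, rapid mixing ends at $\beta=\frac2\Delta\log q+o(1)$, by Theorems~\ref{th:fast} and~\ref{th:slow}.
\item[(c)] Approximating $Z$ is \#BIS-hard beyond $\beta=\frac2\Delta\log q+o(1)$; see~\cite{GSVY}.
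\end{itemize}
So, unless \#BIS has an FPRAS, no sampling algorithm has an asymptotically larger range than the Glauber dynamics from a random start.

The earlier polynomial-time algorithms that we know of for this class of graphs, beyond tree uniqueness, do not use the Potts Glauber dynamics. Borgs, Chayes, Helmuth, Perkins and Tetali~\cite{BCHPT} reach $\beta=\frac{3}{2\Delta}\log q$ for large $q$ by the cluster expansion. Coulson, Davies, Kolla, Patel and Regts~\cite{CDKPR} approach the coefficient $2/\Delta$ when $\Delta$ is large and $q$ is much larger still. Miao~\cite{Miao} treats $\lambda-1\leq(\lambda_o-1)/10$. For arbitrary parameters, Liu and Yin~\cite{LY} give a subexponential algorithm.

On special graphs more is known. The Potts Glauber dynamics mixes rapidly on random regular graphs throughout uniqueness~\cite{BGPZ}. High-entropy starts have been analysed on the complete graph~\cite{BGZ}. The random-cluster dynamics, which is monotone, has been studied from extremal starts on lattices~\cite{GS} and on random regular graphs~\cite{GGS}.

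Several ingredients below have precedents. The use of relative entropy to find a nearly stationary time goes back to Holley and Stroock~\cite{HS}, and is developed for slowly mixing chains in~\cite{LMRRW}. Warm-start arguments for annealing appear in~\cite{HMRW}. Lemma~\ref{le:unique} is a quantitative finite analogue of the uniqueness of the random-cluster measure in the absence of percolation~\cite[Chapter~5]{Gri}. The subgraph weights in Section~\ref{se:extremal} are the polymer weights of~\cite{BCHPT,CDKPR}. Comparisons of Potts dynamics with two-state processes are used at low temperature in~\cite{GSS}.

Our results have two limitations. For fixed $q$, Theorem~\ref{th:fast} stops short of $\lambda_o$, and we do not know whether a random start succeeds for all $\lambda<\lambda_o$. Also, the exponent $C$ that we obtain is large, and it grows as the hypothesis approaches equality.

\section{Mixing time upper bounds}\label{se:upper}

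The Potts Glauber dynamics is not monotone for $q\geq3$. Our plan is to show that a nearly stationary law $\nu$ with small clusters yields a law $\nu^*$ which is nearly stationary for the random-cluster dynamics. That chain is monotone, and monotonicity will force $\nu^*$ to be close to $\varphi$. Throughout this section we put
\[
B=q\,(4\lambda)^\Delta.
\]

\subsection{Preliminaries}\label{se:prelim}

Let $\Gamma_x$ be the set of connected subgraphs $(S,A)$ of $G$ with $x\in S$. These can be listed by an \emph{exploration}. Order $E$, and begin with $S=\{x\}$ and $A=\emptyset$. While some unexamined edge has an end in $S$, examine the first such edge and either reject or accept it. An accepted edge is added to $A$, and its ends are added to $S$.

The possible outcomes are exactly the elements of $\Gamma_x$, each arising once. The outcome $(S,A)$ involves at most $\Delta|S|$ binary choices, so
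\begin{equation}\label{eq:count}
|\{(S,A)\in\Gamma_x:|S|\leq L\}|\leq2^{\Delta L}.
\end{equation}

We write $\KL$ for relative entropy. The next lemma shows that any heat-bath chain soon becomes nearly stationary, however slowly it mixes.

\begin{lemma}\label{le:entropy}
Let $\psi$ be a positive distribution on a product of $N$ finite sets. Let $M_i$ resample coordinate $i$ from its conditional law under $\psi$, and put $M=N^{-1}\sum_iM_i$. For every distribution $\nu$ and every integer $T\geq1$ there is some $0\leq t<T$ with
\[
\max_i\,\tv{\nu M^tM_i-\nu M^t}\leq\sqrt{\frac{N\,\KL(\nu\|\psi)}{2T}}.
\]
\end{lemma}

\begin{proof}
For any $\rho$, the chain rule gives $\KL(\rho\|\psi)=\KL(\rho\|\rho M_i)+\KL(\rho M_i\|\psi)$. Hence, by convexity,
\[
\KL(\rho M\|\psi)\leq\KL(\rho\|\psi)-\frac1N\sum_i\KL(\rho\|\rho M_i).
\]
Sum this over $\rho=\nu M^t$ for $0\leq t<T$. For some $t$ we obtain $\sum_i\KL(\nu M^t\|\nu M^tM_i)\leq N\,\KL(\nu\|\psi)/T$. Now apply Pinsker's inequality.
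\end{proof}

For $e\in E$ and $F\subseteq E\setminus\{e\}$, let
\[
r_e(F)=\frac{\varphi(F+e)}{\varphi(F)}=
\begin{cases}
w&\text{if $F$ connects the ends of $e$,}\\
w/q&\text{otherwise.}
\end{cases}
\]
Let $H_e$ resample the state of $e$ from its conditional law under $\varphi$, and put $H=m^{-1}\sum_eH_e$. Write $\preceq$ for stochastic domination. Since $r_e$ is increasing in $F$, the relation $\rho\preceq\rho'$ implies $\rho H\preceq\rho'H$.

Define the \emph{defect} of a distribution $\rho$ on subsets of $E$ by
\[
D(\rho)=\max_{e\in E}\sum_{F\not\ni e}|\rho(F+e)-r_e(F)\rho(F)|.
\]
Then $D(\varphi)=0$. A direct calculation gives
\[
\tv{\rho H_e-\rho}=\sum_{F\not\ni e}\frac{|\rho(F+e)-r_e(F)\rho(F)|}{1+r_e(F)}.
\]
Since $1+r_e\leq\lambda$, it follows that
\begin{equation}\label{eq:defect}
\max_e\tv{\rho H_e-\rho}\leq D(\rho)\leq\lambda\max_e\tv{\rho H_e-\rho}.
\end{equation}
The definition of $D$ also gives
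\begin{equation}\label{eq:lip}
D(\rho')\leq D(\rho)+2\lambda\tv{\rho-\rho'}.
\end{equation}

\subsection{From colourings to edge sets}

Given $\nu$, let $\tilde\nu$ be the joint law of the pair $(\sigma,F)$ used to define $\nu^*$. Let $\hat\nu$ be the joint law obtained by drawing $F$ from $\nu^*$ and giving each cluster an independent uniform colour. The weight $\tilde\pi(\sigma,F)$ is proportional to $w^{|F|}$ if every edge of $F$ is monochromatic, and is zero otherwise. Therefore $\tilde\pi=\hat\pi$.

\begin{lemma}\label{le:lift}
For every distribution $\nu$ on $[q]^V$ and every integer $L\geq1$,
\[
\tv{\tilde\nu-\hat\nu}\leq n\Big(\max_x\nu^*(|C_x|>L)+B^LR(\nu)\Big).
\]
Moreover, $D(\nu^*)\leq2\lambda\tv{\tilde\nu-\hat\nu}$.
\end{lemma}

\begin{proof}
Put $f=\nu/\pi$ and $b=q\lambda^\Delta$. Let $\sigma^{S,a}$ be obtained from $\sigma$ by giving colour $a$ to every vertex of $S$. We first claim that
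\begin{equation}\label{eq:block}
\E_\pi|f(\sigma)-f(\sigma^{S,a})|\leq4|S|\,b^{|S|}R(\nu).
\end{equation}
List $S$ as $x_1,\ldots,x_s$, and let $\sigma^i$ be obtained by recolouring only $x_1,\ldots,x_i$. A given colouring arises as $\sigma^i$ from at most $q^i$ colourings $\sigma$, and $\pi(\sigma)\leq\lambda^{\Delta i}\pi(\sigma^i)$. So when $\sigma$ has law $\pi$, the law of $\sigma^i$ is at most $b^i\pi$ pointwise.

Let $g_i=f-P_{x_i}f$. By reversibility, $\E_\pi|g_i|=2\tv{\nu-\nu P_{x_i}}\leq2R(\nu)$. The function $P_{x_i}f$ does not depend on the colour of $x_i$, so
\[
f(\sigma^{i-1})-f(\sigma^i)=g_i(\sigma^{i-1})-g_i(\sigma^i).
\]
Taking absolute values and expectations, and summing over $i$, proves~\eqref{eq:block}.

Now let $Q_x$ act on pairs $(\sigma,F)$ by giving $C_x$ a uniformly random colour. With respect to $\tilde\pi$, the law $\tilde\nu$ has density $f(\sigma)$ and the law $\tilde\nu Q_x$ has density $q^{-1}\sum_af(\sigma^{C_x,a})$.

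Since $Q_x$ does not change $F$, the pairs with $|C_x|>L$ contribute at most $\nu^*(|C_x|>L)$ to $\tv{\tilde\nu Q_x-\tilde\nu}$. For the remaining pairs, sum over the possible sets $C_x$. By~\eqref{eq:count} and~\eqref{eq:block}, their contribution is at most
\[
\tfrac12\cdot2^{\Delta L}\cdot4L\,b^LR(\nu)\leq B^LR(\nu).
\]
Applying $Q_x$ for every vertex $x$ in turn transforms $\tilde\nu$ into $\hat\nu$. Markov kernels do not increase total variation distance, so the first assertion follows from the triangle inequality.

For the second, let $e=xy$ and $F\not\ni e$. The definition of $\tilde\nu$ gives $\tilde\nu(\sigma,F+e)=w\,\mathbf 1[\sigma(x)=\sigma(y)]\,\tilde\nu(\sigma,F)$. Hence
\[
\nu^*(F+e)=w\!\!\sum_{\sigma:\,\sigma(x)=\sigma(y)}\!\!\tilde\nu(\sigma,F),
\qquad
r_e(F)\,\nu^*(F)=w\!\!\sum_{\sigma:\,\sigma(x)=\sigma(y)}\!\!\hat\nu(\sigma,F),
\]
where the second identity comes from the definition of $\hat\nu$. Subtract, take absolute values and sum over $F$.
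\end{proof}

\subsection{Uniqueness under small clusters}

The next lemma takes the place of a spatial mixing hypothesis. Its idea is that, among stationary laws, the \emph{larger} law gives each individual cluster the \emph{smaller} probability. If the small clusters carry nearly all of the mass, then the two laws must nearly agree.

\begin{lemma}\label{le:unique}
Suppose that $\rho\preceq\rho'$ and that $D(\rho),D(\rho')\leq\delta$. Then for every integer $L\geq1$,
\[
\tv{\rho-\rho'}\leq m\Big(\max_x\rho'(|C_x|>L)+2B^L\delta\Big).
\]
\end{lemma}

\begin{proof}
Fix $x$ and $\gamma=(S,A)\in\Gamma_x$ with $|S|\leq L$. Let $\mathcal E_\gamma$ be the event that the cluster of $x$, as a subgraph, equals $\gamma$. Let $\mathcal I_S$ be the event that no edge of $F$ meets $S$.

List $A$ as $e_1,\ldots,e_k$, and let $\mathcal J_i$ be the event that the edges of $F$ meeting $S$ are exactly $e_1,\ldots,e_i$. Thus $\mathcal J_0=\mathcal I_S$ and $\mathcal J_k=\mathcal E_\gamma$. The map $F\mapsto F+e_i$ is a bijection from $\mathcal J_{i-1}$ to $\mathcal J_i$. On $\mathcal J_{i-1}$ the ratio $r_{e_i}(F)$ takes a constant value $r_i\leq\lambda$, determined by $e_1,\ldots,e_i$. Therefore
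\[
|\rho(\mathcal J_i)-r_i\,\rho(\mathcal J_{i-1})|\leq\delta.
\]
With $w_\gamma=r_1\cdots r_k=w^{|A|}q^{1-|S|}$, iteration gives
\[
|\rho(\mathcal E_\gamma)-w_\gamma\,\rho(\mathcal I_S)|\leq k\lambda^k\delta\leq(2\lambda)^{\Delta L}\delta.
\]
The same holds for $\rho'$. The event $\mathcal I_S$ is decreasing, so $\rho'(\mathcal I_S)\leq\rho(\mathcal I_S)$. Hence
\[
\rho'(\mathcal E_\gamma)\leq\rho(\mathcal E_\gamma)+2(2\lambda)^{\Delta L}\delta.
\]
Let $e$ be an edge at $x$. Sum the last inequality over those $\gamma$ with $|S|\leq L$ and $e\in A$. Using~\eqref{eq:count}, we find that
\[
\rho'(e\in F)\leq\rho(e\in F)+\rho'(|C_x|>L)+2B^L\delta.
\]
Finally, a monotone coupling shows that $\tv{\rho-\rho'}\leq\sum_e\big(\rho'(e\in F)-\rho(e\in F)\big)$.
\end{proof}

\subsection{From near-stationarity to equilibrium}

\begin{proof}[Proof of Theorem~\ref{th:local}]
If $m=0$ then $\hat\nu=\tilde\pi$, and Lemma~\ref{le:lift} with $L=1$ suffices. So assume that $m\geq1$.

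We choose four parameters in turn. Let $L$ be the least positive integer with $Ke^{-cL}\leq\varepsilon/(16m)$, and put
\[
\delta=\frac{\varepsilon}{16mB^L},\qquad T=\Big\lceil\frac{\lambda^2m^2\log\lambda}{\delta^2}\Big\rceil.
\]
Let $L'$ be the least positive integer with $nKe^{-cL'}\leq\delta/(12\lambda^2T)$. The quantities $B^L$, $1/\delta$, $T$ and $B^{L'}$ are each at most $(n/\varepsilon)^{O(1)}$, where the implied constant depends only on $q,\Delta,\lambda_1,K$ and $c$. We may therefore choose $C$ so that the hypothesis on $R(\nu)$ gives
\[
nB^{L'}R(\nu)\leq\frac{\delta}{12\lambda^2T}.
\]
Applying Lemma~\ref{le:lift} with $L'$, we obtain
\begin{equation}\label{eq:close}
\tv{\tilde\nu-\hat\nu}\leq\frac{\delta}{6\lambda^2T},\qquad D(\nu^*)\leq\frac{\delta}{3\lambda T}.
\end{equation}

Let $\rho_\emptyset$ be the point mass at the empty edge set. Since $\varphi(\emptyset)\geq\lambda^{-m}$, we have $\KL(\rho_\emptyset\|\varphi)\leq m\log\lambda$. By Lemma~\ref{le:entropy} and~\eqref{eq:defect}, there is some $t<T$ such that $\rho=\rho_\emptyset H^t$ satisfies $D(\rho)\leq\delta$. Put $\rho'=\nu^*H^t$. Monotonicity of $H$ gives
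\[
\rho\preceq\varphi\qquad\text{and}\qquad\rho\preceq\rho'.
\]
Lemma~\ref{le:unique}, applied to the first pair, shows that $\tv{\rho-\varphi}\leq3\varepsilon/16$.

For the second pair, \eqref{eq:defect} and~\eqref{eq:close} give
\[
\tv{\rho'-\nu^*}\leq t\,\tv{\nu^*H-\nu^*}\leq T\,D(\nu^*)\leq\frac{\delta}{3\lambda}.
\]
Hence $D(\rho')\leq\delta$ by~\eqref{eq:lip}. Also, for every $x$,
\[
\rho'(|C_x|>L)\leq Ke^{-cL}+\delta\leq\frac{2\varepsilon}{16m}.
\]
So Lemma~\ref{le:unique} gives $\tv{\rho-\rho'}\leq4\varepsilon/16$.

Combining these bounds, $\tv{\nu^*-\varphi}\leq\delta+7\varepsilon/16$. Both $\hat\nu$ and $\tilde\pi$ colour the clusters uniformly, so $\tv{\hat\nu-\tilde\pi}=\tv{\nu^*-\varphi}$. Therefore
\[
\tv{\nu-\pi}\leq\tv{\tilde\nu-\hat\nu}+\tv{\hat\nu-\tilde\pi}\leq2\delta+\frac{7\varepsilon}{16}\leq\varepsilon.\qedhere
\]
\end{proof}

We will use Theorem~\ref{th:local} in the following form.

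\begin{proposition}\label{pr:criterion}
Fix $q,\Delta,\lambda_1,K$ and $c$ as in Theorem~\ref{th:local}. There is a constant $C'$ such that the following holds for $1<\lambda\leq\lambda_1$ and $\varepsilon\in(0,\frac12)$. If $(\nu P^t)^*$ is $(K,c)$-subcritical for every $t\geq0$, then $\tv{\nu P^t-\pi}\leq\varepsilon$ for all $t\geq(n/\varepsilon)^{C'}$.
\end{proposition}

\begin{proof}
Letting $t\to\infty$ shows that $\varphi$ is $(K,c)$-subcritical. For any $\nu$ we have $\KL(\nu\|\pi)\leq n\log q+m\log\lambda$. So Lemma~\ref{le:entropy} provides a time $t\leq(n/\varepsilon)^{O(1)}$ with $R(\nu P^t)\leq(\varepsilon/n)^C$. Theorem~\ref{th:local} applies at that time, and the distance to $\pi$ never increases afterwards.
\end{proof}

\subsection{Dominating a colour class}

It remains to show that the dynamics started from $\nu_0$ keeps its clusters small. We compare each colour class with a monotone lattice gas. For $Y\subseteq V$ let
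\[
W(Y)=\lambda^{e(Y)}(q-1)^{-|Y|},
\]
and let $\zeta$ be the distribution proportional to $W$. The heat-bath chain for $\zeta$ chooses a uniformly random vertex. If this vertex has $j$ neighbours in $Y$, then it is placed in $Y$ with probability
\[
g(j)=\frac{\lambda^j}{\lambda^j+q-1},
\]
and is left out of $Y$ otherwise.

\begin{lemma}\label{le:dom}
Fix a colour $a$. Let $S_t$ be the set of vertices coloured $a$ at time $t$ in the Glauber dynamics started from $\nu_0$. Let $(Y_t)$ be the heat-bath chain for $\zeta$ with $Y_0=S_0$. The two chains can be coupled so that $S_t\subseteq Y_t$ for all $t$. Moreover, for every $t$ the law of $Y_t$ is stochastically dominated by $\zeta$, and is at most $W$ pointwise.
\end{lemma}

\begin{proof}
A vertex with $j$ neighbours coloured $a$ receives colour $a$ with probability at most $g(j)$, because each other colour has weight at least $1$. Since $g$ is increasing, updating the same vertex in both chains gives the coupling.

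The set $Y_0$ contains each vertex independently with probability $1/q=g(0)$. Every single-vertex conditional probability under $\zeta$ is at least this, so the law of $Y_0$ is dominated by $\zeta$. This persists for all $t$, as the chain is monotone and preserves $\zeta$.

Finally, $\Prob(Y_0=Y)=(1-1/q)^n(q-1)^{-|Y|}\leq W(Y)$. This bound also persists, because $W$ is an invariant measure.
\end{proof}

\begin{lemma}\label{le:tail}
For every $t\geq0$, every $x\in V$ and every $\ell\geq1$,
\[
(\nu_0P^t)^*(|C_x|\geq\ell)\leq\sum_{(S,A)\in\Gamma_x:\ |S|\geq\ell}w^{|A|}q^{1-|S|}.
\]
\end{lemma}

\begin{proof}
If $x$ has colour $a$, then $C_x$ is the cluster of $x$ in bond percolation on $G[S_t]$ with parameter $1-1/\lambda$. The probability that $x$ lies in a given set, and that its percolation cluster there has at least $\ell$ vertices, is an increasing function of that set. By Lemma~\ref{le:dom}, we may replace $S_t$ by a set $Y$ drawn from $\zeta$. Summing over $a$ costs a factor $q$.

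Let $F$ be the set of open edges in $G[Y]$. The pair $(Y,F)$ has probability proportional to $w^{|F|}(q-1)^{|V\setminus Y|}$. Write $\Xi(G)$ for the sum of these weights. For $(S,A)\in\Gamma_x$, the probability that $x\in Y$ and that its cluster equals $(S,A)$ is
\[
w^{|A|}\,\frac{\Xi(G-S)}{\Xi(G)}.
\]
The pairs in which no edge of $F$ meets $S$ have total weight $q^{|S|}\,\Xi(G-S)$, since each vertex of $S$ contributes $1+(q-1)$. Hence $\Xi(G)\geq q^{|S|}\,\Xi(G-S)$, and the lemma follows.
\end{proof}

\section{An extremal problem}\label{se:extremal}

Lemma~\ref{le:tail} leads to the following question. For which $y>0$ is the sum of $w^{|A|}y^{|S|-1}$ over $\Gamma_x$ bounded, uniformly over all graphs of maximum degree $\Delta$? A large connected $\Delta$-regular graph is a subgraph of itself, so $y\leq w^{-\Delta/2}$ is necessary. We show that this condition is asymptotically sufficient as $\lambda\to\infty$.

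\begin{theorem}\label{th:ext}
Let $\lambda>1$ and $y=(\lambda^{\Delta/2}+\lambda^{(\Delta-1)/2})^{-1}$. For every graph of maximum degree at most $\Delta$ and every vertex $x$,
\[
\sum_{(S,A)\in\Gamma_x}w^{|A|}y^{|S|-1}\leq\lambda^{\Delta/2}.
\]
\end{theorem}

\begin{proof}
Put $\alpha=\sqrt\lambda$, so that $w=\alpha^2-1$ and $wy\alpha^{\Delta-1}=\alpha-1$. Consider the binary tree of choices made by the exploration of Section~\ref{se:prelim}. At a node with current subgraph $(S,A)$, let $h$ be the number of pairs $(u,e)$ in which $u\in S$ and $e$ is an unexamined edge at $u$. Give this node the value
\[
w^{|A|}y^{|S|-1}\alpha^h.
\]
We claim that the values of the two children of a node sum to at most the value of the node.

Suppose first that the edge being examined has both ends in $S$. Then $h$ falls by $2$ in either child. The sum of the two values, divided by the value of the parent, is
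\[
(1+w)\,\alpha^{-2}=1.
\]

Now suppose that the edge has exactly one end in $S$. Rejecting it lowers $h$ by $1$. Accepting it adds one edge and one vertex, and raises $h$ by at most $\Delta-2$. In this case the ratio is at most
\[
\alpha^{-1}\big(1+wy\alpha^{\Delta-1}\big)=1.
\]

This proves the claim. The leaves correspond to the elements of $\Gamma_x$ and have $h=0$, while the root has value at most $\alpha^\Delta$.
\end{proof}

\section{Slow mixing}\label{se:slow}

In this section we show that, in the range of Theorem~\ref{th:slow}, the dynamics keeps every colour class small for exponentially long, although such colourings have exponentially small Gibbs probability.

We use the configuration model~\cite{Bol}. Each vertex is given $\Delta$ points, and the $N=\Delta n$ points are matched uniformly at random, where $N$ is even. The resulting multigraph is simple with probability bounded away from zero. Conditioned on being simple, it is a uniformly random $\Delta$-regular graph.

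\begin{lemma}\label{le:pairs}
Fix a collection of $M$ pairs of points, and let $X$ be the number of them which appear in the random matching. Then $\E\lambda^X\leq\exp(e\lambda M/N)$.
\end{lemma}

\begin{proof}
The probability that $k$ given disjoint pairs all appear is $\prod_{i=0}^{k-1}(N-1-2i)^{-1}$. By concavity of the logarithm,
\[
\sum_{j=1}^{N/2}\log(2j-1)\geq\int_0^{N/2}\log(2s)\,ds=\frac N2\log\frac Ne.
\]
So the numbers $1,3,\ldots,N-1$ have geometric mean at least $N/e$, and the same is true of the largest $k$ of them. Therefore
\[
\E\lambda^X=\sum_{k\geq0}w^k\,\E\binom Xk\leq\sum_{k\geq0}\frac{(wM)^k}{k!}\Big(\frac eN\Big)^k\leq\exp(e\lambda M/N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:slow}]
Put $\kappa=\eta/(e\Delta\lambda)$ and $r=\lfloor\kappa n\rfloor$, and take $n$ large enough that $r\geq\kappa n/2$. Let $\mathcal A$ be the set of colourings in which every colour class has fewer than $r$ vertices.

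For $\sigma\in\mathcal A$, at most $\kappa\Delta^2n^2/2$ pairs of points are monochromatic. By Lemma~\ref{le:pairs} and the upper bound on $q$,
\[
\E\sum_{\sigma\in\mathcal A}\lambda^{\mu(\sigma)}\leq q^ne^{\eta n/2}\leq\lambda^{\Delta n/2}e^{-\eta n/2}.
\]
A set of $r$ vertices contains at most $\Delta^2r^2/2$ pairs of points. By Lemma~\ref{le:pairs} and the lower bound on $q$,
\[
\E\sum_{|Y|=r}W(Y)\leq\Big(\frac{en}{r}\cdot\frac{e^{\eta/2}}{q-1}\Big)^r\leq\Big(\frac{4e^{5/2}\Delta\lambda}{\eta q}\Big)^r\leq4^{-r}.
\]
Every $\Delta$-regular graph has $Z\geq\lambda^{\Delta n/2}$. So Markov's inequality shows that, with probability tending to $1$, the random regular graph satisfies
\begin{equation}\label{eq:good}
\pi(\mathcal A)\leq e^{-\eta n/4}\qquad\text{and}\qquad\sum_{|Y|=r}W(Y)\leq2^{-r}.
\end{equation}

Fix a graph satisfying~\eqref{eq:good} and a colour $a$, and let $(Y_t)$ be as in Lemma~\ref{le:dom}. That lemma gives $\Prob(|Y_s|=r)\leq2^{-r}$ for every $s$. Also,
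\[
\Prob(|Y_0|\geq r)\leq\binom nrq^{-r}\leq\sum_{|Y|=r}W(Y)\leq2^{-r}.
\]
The size of $Y_s$ changes by at most one in each step, so $\Prob(|Y_t|\geq r)\leq(t+1)2^{-r}$. A union bound over the colours gives $\nu_0P^t(\mathcal A)\geq1-q(t+1)2^{-r}$. Hence
\[
\tv{\nu_0P^t-\pi}\geq1-q(t+1)2^{-r}-e^{-\eta n/4},
\]
which proves the theorem for a sufficiently small $c>0$.
\end{proof}

We finish with the two remaining proofs.

\begin{proof}[Proof of Theorem~\ref{th:fast}]
Let $y$ be as in Theorem~\ref{th:ext} and put $z=qy$, so that $z>1$ by hypothesis. Lemma~\ref{le:tail} and Theorem~\ref{th:ext} give, for all $t$, $x$ and $\ell$,
\[
(\nu_0P^t)^*(|C_x|\geq\ell)\leq z^{1-\ell}\sum_{(S,A)\in\Gamma_x}w^{|A|}y^{|S|-1}\leq\lambda^{\Delta/2}z^{1-\ell}.
\]
So Proposition~\ref{pr:criterion} applies with $K=z\lambda^{\Delta/2}$ and $c=\log z$.

For the FPRAS, add the edges of $G$ one at a time to the edgeless graph, whose partition function is $q^n$. Adding an edge multiplies the partition function by $1+wp$, where $p$ is the Gibbs probability that its ends have the same colour before it is added. Every intermediate graph has maximum degree at most $\Delta$, so $p$ can be estimated by sampling. Each factor lies in $[1,\lambda]$, so polynomially many samples give the product to the required relative accuracy.
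\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:anneal}]
Let $\pi_i$, $\varphi_i$, $Z_i$ and $P_{(i)}$ denote the Gibbs distribution, the random-cluster measure, the partition function and the Glauber dynamics at activity $\lambda^{i/m}$. In particular $\pi_0=\nu_0$ and $\pi_m=\pi$. The random-cluster measure increases stochastically with the activity~\cite[Theorem~3.21]{Gri}, so every $\varphi_i$ is $(K,c)$-subcritical.

For each colouring $\sigma$ we have $\pi_{i-1}(\sigma)/\pi_i(\sigma)\leq Z_i/Z_{i-1}\leq\lambda$. Hence $\pi_{i-1}P_{(i)}^t\leq\lambda\pi_i$ pointwise for all $t$. The corresponding law on edge sets, formed at activity $\lambda^{i/m}$, is then at most $\lambda\varphi_i$ pointwise. So it is $(\lambda K,c)$-subcritical.

By Proposition~\ref{pr:criterion} with $\lambda_1=\lambda$, we may choose $C$ so that
\[
\tv{\pi_{i-1}P_{(i)}^t-\pi_i}\leq\varepsilon/m\qquad\text{for all $i$ and all }t\geq(n/\varepsilon)^C.
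\]
Later stages do not increase total variation distance, so the errors of the $m$ stages sum to at most $\varepsilon$.
\end{proof}

\end{document}
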